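\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sech}{sech}
\newcommand{\la}[1]{\langle #1\rangle}
\newcommand{\inn}{{\mathrm{in}}}
\newcommand{\out}{{\mathrm{out}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\begin{document}

\title{Extremes of harmonic measure on SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper has two aims: to describe the extreme values of harmonic measure on SLE curves, and to find the exact size of the integral means at the exponents where these values take over. Both are achieved in Theorem \ref{main}. At the two phase transitions predicted by Beliaev and Smirnov, the normalized integral means converge to a random measure. Beyond the transitions they have stable limit laws. The maximum and the minimum of $\log|f'|$, centered with a $\log\log$ correction, converge to randomly shifted Gumbel laws. As a by-product, the SLE map is H\"older continuous in the bulk with the critical exponent itself.

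\subsection{Integral means spectrum}

Let $f$ be a conformal map of the upper half-plane. The density of harmonic measure on the image of the line $\Im z=\eps$ is $1/|f'|$. Its multifractal structure is recorded by the {\em integral means} $\int_I|f'(x+i\eps)|^t\,dx$, whose growth exponent $\beta(t)$ as $\eps\to0$ is the {\em integral means spectrum}. See \cite{OA,BIPS} for the recent progress on universal bounds for $\beta$.

For $SLE_\kappa$ put $\mu=(4+\kappa)^2/4\kappa$. Confirming a prediction of Duplantier \cite{Du}, Beliaev and Smirnov \cite{BS} (see also \cite{BDZ}) showed that the average bulk spectrum is
$$
\bar\beta(t)=-t+\mu\bigl(1-\sqrt{1-2t/\mu}\bigr),\qquad t\le 3\mu/8 .
$$
They conjectured that the almost sure spectrum equals $\bar\beta$ on $[t_-,t_+]$ and is linear outside, with slopes $1-\alpha_\pm$, where
$$
t_\pm=\frac{-1-2\mu\pm(1+\mu)\sqrt{1+2\mu}}{\mu},\qquad
\alpha_\pm=1-\frac{1\pm\sqrt{1+2\mu}}{\mu}.
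$$
Gwynne, Miller and Sun \cite{GMS} proved this. They also showed that in the bulk the map is H\"older with every exponent below $\alpha_+$ and with none above it. Their results determine the integral means and the extremes of $|f'|$ up to factors $\eps^{o(1)}$.

Much more is known for branching processes \cite{Br,HS,Ai,AS}, for Gaussian log-correlated fields \cite{BrDZ,BL,DRSV,MRV} and for circular ensembles \cite{PZ}. There a transition of this kind is called {\em freezing}, and it comes with universal logarithmic corrections and limit laws. We prove that SLE has the same behavior, although $\log|f'|$ is not Gaussian and has no exact tree structure. To our knowledge even the logarithmic corrections are new.

\subsection{Schramm--Loewner Evolution}

Let $W/\sqrt\kappa$ be a standard Brownian motion. The centered reverse Loewner flow is
\begin{equation}\label{flow}
dh_s(z)=-\frac{2}{h_s(z)}\,ds+dW_s,\qquad h_0(z)=z .
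\end{equation}
A real point follows this equation until it hits $0$, when we say that it is {\em swallowed}. Fix $T>0$ and put $f=h_T$. This map has the law of the centered Riemann map onto the complement of the chordal $SLE_\kappa$ hull at time $T$, and it extends continuously to $\R$ \cite{RS,LSW}. The {\em bulk} is the open set $\{x\ne0:\Im f(x)>0\}$. It parametrizes the boundary of the hull without its tip and base.

\subsection{Results and organization of the paper}

Throughout, $(t,\alpha)$ is either $(t_-,\alpha_-)$ with any $\kappa>0$, or $(t_+,\alpha_+)$ with $\kappa\neq4$. We write
$$
b=\bar\beta(t)=t(1-\alpha)-1,\qquad n=\log(1/\eps).
$$

\begin{theorem}\label{main}
There is a non-atomic random measure $\nu_f$ on the bulk, determined by $f$, which is almost surely finite and positive on every compact interval of the bulk, and there are deterministic constants $c_*,c_p\in(0,\infty)$, with the following properties. Let $I$ be a compact interval. On the event that $I$ lies in the bulk, as $\eps\to0$,
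\begin{gather}
\sqrt n\,\eps^{b}\int_I|f'(x+i\eps)|^t\,dx\longrightarrow\nu_f(I)\quad\text{in probability},\label{crit}\\
\max_{x\in I}\,t\log|f'(x+i\eps)|-(b+1)n+\tfrac32\log n\longrightarrow\log\bigl(c_*\nu_f(I)\bigr)+\mathsf G,\label{max}\\
n^{3p/2}\eps^{p(b+1)-1}\int_I|f'(x+i\eps)|^{pt}\,dx\longrightarrow\bigl(c_p\nu_f(I)\bigr)^p\,\mathsf S_p,\qquad p>1.\label{frozen}
\end{gather}
The last two limits hold in law, jointly with $f$. The variables $\mathsf G$ and $\mathsf S_p$ are independent of $f$, with $\P(\mathsf G\le w)=\exp(-e^{-w})$ and $\E e^{-a\mathsf S_p}=\exp(-a^{1/p})$.
\end{theorem}

For $t=t_-$ formula \eqref{max} describes the largest density of harmonic measure, and for $t=t_+$ the smallest.

\begin{corollary}\label{holder}
Let $\kappa\ne4$ and $\delta>0$. Almost surely, for every compact interval $I$ in the bulk there is $C<\infty$ such that
$$
\max_{x\in I}|f'(x+i\eps)|\le C\eps^{\alpha_+-1}n^{-1/(2t_+)}(\log n)^{(1+\delta)/t_+},\qquad n\ge2 .
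$$
In particular $f$ is $\alpha_+$-H\"older on $I$.
\end{corollary}

The martingale that we use comes from \cite{RS,BS}, and the associated time change and change of measure are those of Lawler \cite{La}. Barriers and entropic repulsion are borrowed from the theory of branching processes \cite{Br,Ai,AS}, and Lemma \ref{walk} adapts the method of \cite{DW}. Three steps are specific to the Loewner flow. We read the trajectory of a point from both ends as a pair of random walks, we obtain two-point estimates by cutting a piece out of the driving function, and we derive the Poisson structure from the independence of its past and future.

In Section \ref{s:means} we state the moment estimates and deduce the results from them. Section \ref{s:point} studies the flow of one point, and Section \ref{s:est} proves the estimates. Section \ref{s:rem} lists what remains open.

\section{Integral means at and beyond the transition}\label{s:means}

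\subsection{Moment estimates}

It is convenient to stop the flow at a fixed height instead of a fixed time. Put $Y_s=\Im h_s(z)$ and
$$
d_s(z)=\log\frac{Y_s}{Y_0|h_s'(z)|}.
$$
By \eqref{flow}, $\partial_s\log Y_s=2/|h_s|^2$ and $\partial_sd_s=4Y_s^2/|h_s|^4$. Hence
\begin{equation}\label{dY}
0\le d_{s'}-d_s\le2\log(Y_{s'}/Y_s),\qquad s\le s'.
\end{equation}
Let $s(z)$ be the first time that $Y_s\ge1$, and set
$$
D(z)=d_{s(z)}(z),\qquad V(z)=t\bigl(D(z)+\alpha\log\Im z\bigr).
$$
For $\Im z=\eps$ we have $e^{-V(z)}=\eps^{b+1}|h'_{s(z)}(z)|^t$. The Koebe theorem, the Schwarz--Pick lemma and \eqref{dY} show that {\em $d_s$, $D$ and $V$ are Lipschitz in the hyperbolic metric}, with deterministic constants. If the superscript $(s)$ refers to the driving function $W_{s+\cdot}-W_s$, then
\begin{equation}\label{markov}
D(z)=d_{s\wedge s(z)}(z)+D^{(s)}(h_s(z)).
\end{equation}

By symmetry we may fix a compact interval $I\subset(0,\infty)$, on which constants may depend. For $x\in I$ we write
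$$
z=x+i\eps,\qquad z_u=x+ie^{-u},\qquad v_n=\tfrac32\log n .
$$
We call $u$ the {\em depth}. Define the events
\begin{align*}
R_y&=\{V(z_u)\ge-y-u^{1/5}\text{ for }0\le u\le n\},\\
R'_y&=\{V(z_u)\ge V(z)-y-(n-u)^{1/5}\text{ for }0\le u\le n\},
\end{align*}
and the measure $\Q=e^{n-V(z)}\,\P$.

\begin{proposition}\label{upper}
For $n,y\ge1$ and $v\in\R$, the total mass of $\Q$ is at most $C$, and
$$
\Q(R_y)\le Cy\,n^{-1/2},\qquad \Q(R_y,\ R_y',\ v\le V(z)\le v+1)\le Cy^3n^{-3/2}.
$$
\end{proposition}

\begin{lemma}\label{barrier}
Let $\mathcal B_y$ be the event that, for all $x\in I$ and $0\le u\le n$,
$$
V(z_u)\ge B(u):=\max\bigl(-u^{1/5},\,v_n-(n-u)^{1/5}\bigr)-y .
$$
Then $\P(\mathcal B_y^c)\le Cy^3e^{-y}$ for $y\ge1$ and large $n$.
\end{lemma}

\begin{proof}
Let $m$ be the integer part of the least depth at which the barrier is reached. By the Lipschitz property, on a set of $x$ of measure at least $ce^{-m}$ we have $|V(z_m)-B(m)|\le C$, while $V(z_u)\ge B(u)$ for $u\le m$. Apply Markov's inequality and Proposition \ref{upper} at depth $m$. If the first term in $B(m)$ is the larger one, the probability is at most $Ce^{-y-m^{1/5}}$. Otherwise $m\ge n/3$, and the events $R_{y+C}$ and $R'_C$ hold at depth $m$. The probability is then at most $Cy^3m^{-3/2}e^{B(m)}\le Cy^3e^{-y-(n-m)^{1/5}}$. Now sum over $m$.
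\end{proof}

We treat two families of random measures $\xi_n(x)\,dx$ together:
\begin{align*}
\xi_n(x)&=a\sqrt n\,e^{n-V(z)}&&\text{(critical case)},\\
\xi_n(x)&=e^ng(V(z)-v_n)&&\text{(extremal case)}.
\end{align*}
Here $a>0$, and $g\ge0$ is a non-zero Lipschitz function with compact support. We write $\xi_n(A)=\int_A\xi_n$ and $\psi(w)=(1-e^{-w})/w$, with $\psi(0)=1$. Let $\mathcal A$ be the algebra generated by the constants and the variables $\int\varphi(s,W_s)\,ds$, where $\varphi$ is Lipschitz with compact support. It is dense in $L^2(\P)$.

\begin{proposition}\label{good}
In each of the two cases there are events $G_\ell=G_\ell(x,n)$, increasing in $\ell$, such that $\xi_n^\ell(x)=\xi_n(x)1_{G_\ell}$ has the following properties for large $\ell$.
\begin{enumerate}
\item[(a)] For every $y$, $\lim_\ell\limsup_n\sup_x\E[\xi_n(x)-\xi_n^\ell(x);\mathcal B_y]=0$.
\item[(b)] We have $\E\xi^\ell_n(x)\le C_\ell$. For $F\in\mathcal A$ and $R\ge0$,
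$$
\E\bigl[F\,\xi_n^\ell(x)\,\psi\bigl(\xi_n([x-R\eps,x+R\eps])\bigr)\bigr]\to c_{\ell,R}\,\mathfrak h_\ell(x,F).
$$
The functional $\mathfrak h_\ell$ is the same in both cases, and $\mathfrak h_\ell(x,1)>0$. In the critical case $c_{\ell,R}=a$. In the extremal case $c_{\ell,0}>0$, and $c_{\ell,R}$ is multiplied by $e^w$ when $g$ is replaced by $g(\cdot-w)$.
\item[(c)] There is $j_0=j_0(\ell)$ such that, for $j_0\le j\le n-j_0$,
$$
\E\bigl[\xi_n^\ell(x)\,\xi_n^\ell([x+e^{-j},x+e^{1-j}])\bigr]\le C_\ell\exp\bigl(-c\min(j,n-j)^{1/5}\bigr).
$$
On $G_\ell$ the mass $\xi_n([x-R\eps,x+R\eps])$ is at most $C_{\ell,R}$, and in the critical case it tends to $0$ uniformly.
\item[(d)] For $\delta>0$ there is $\delta'>0$ such that, on $G_\ell$, the point $z$ has height at least $\delta'$ by the time $x+\delta$ is swallowed.
\end{enumerate}
\end{proposition}

\subsection{Proof of the main theorem}

By Proposition \ref{upper} and Lemma \ref{barrier}, $\xi_n(I)$ is tight, and the mass of a short interval is small in probability, uniformly in large $n$. We may therefore use intervals with rational endpoints only. By (a), $\xi_n(I)-\xi_n^\ell(I)\to0$ in probability as $n\to\infty$ and then $\ell\to\infty$. By (b) and (c), $\xi_n^\ell(I)$ is bounded in $L^2$.

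We write $\rightharpoonup$ for weak convergence in $L^2(\P)$. The main step is to construct a measure $\nu$ and constants $c$ such that
\begin{equation}\label{laplace}
e^{-\xi_n(I)}\rightharpoonup e^{-c\,\nu(I)}.
\end{equation}
Starting from an arbitrary sequence $n\to\infty$, we pass to a subsequence along which all the weak limits below exist.

\medskip\noindent{\em Step 1. Truncated limits.}
In the critical case with $a=1$, property (b) gives $\xi_n^\ell(A)\rightharpoonup\nu^\ell(A)$, where $\E[F\nu^\ell(A)]=\int_A\mathfrak h_\ell(x,F)\,dx$. By (c), the sum of $\E\nu^\ell(A)^2$ over a partition of $I$ tends to $0$ with the mesh. So $\nu^\ell$ is a non-atomic measure. It increases with $\ell$, and we put $\nu=\lim\nu^\ell$.

\medskip\noindent{\em Step 2. Factorization.}
Let $A^-$ and $A^+$ be intervals adjacent to a point $x_1$ from the left and from the right. We claim that the weak limit of $e^{-\xi_n(A^-)}e^{-\xi_n(A^+)}$ is the product of the weak limits of the factors. The proof also allows $g$ to change finitely many times with $x$. We may remove a $\delta$-neighborhood of $x_1$. Let $\tau$ be the time when $x_1$ is swallowed. The past and the future of $W$ at time $\tau$ are independent.

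Distances between real points increase along the flow, so $h=h_\tau$ is conformal near $A^+$. By \eqref{markov}, uniformly on $A^+$,
\begin{equation}\label{right}
V(z)=V^{(\tau)}\bigl(h(x)+i\eps h'(x)\bigr)-t\alpha\log h'(x)+o(1).
\end{equation}
After the change of variable $x'=h(x)$, the mass $\xi_n(A^+)$ depends on the past, up to $o(1)$, only through the interval $h(A^+)$ and the function $\log h'\circ h^{-1}$. A small uniform change of these data changes it little in probability, uniformly in $n$. This follows from the Lipschitz property and the tightness statements above.

By (a) and (d), up to a small error in probability, $\xi_n(A^-)$ comes from points for which $h(z)$ lies in a fixed compact subset of the half-plane. By \eqref{markov} this part depends on the future only through the restriction of $D^{(\tau)}$ to that set. The dependence is continuous in the same sense.

Both kinds of data range over separable spaces, which we partition into small sets. Up to arbitrarily small errors in $L^2$, the two factors then become finite sums $\sum1_{E_i}X_{n,i}$ and $\sum1_{E'_k}X'_{n,k}$. Here the events do not depend on $n$, the $X_{n,i}$ are bounded functions of the past, and the $X'_{n,k}$ are bounded functions of the future. Weak limits of the products $X_{n,i}X'_{n,k}$ factorize, as one sees by testing against products. The claim follows.

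\medskip\noindent{\em Step 3. The Laplace transform.}
Let $p(A)$ and $p^\ell(A)$ be the weak limits of $1-e^{-\xi_n(A)}$ and $\psi(\xi_n(A))\xi_n^\ell(A)$. Then $p^\ell\uparrow p$. Since $\psi$ decreases, the sum $\sum_Ap^\ell(A)$ over a dyadic partition of $I$ increases under refinement. To find its limit, write
$$
\sum_A\psi(\xi_n(A))\xi_n^\ell(A)=\int_I\psi(\xi_n(A_x))\,\xi_n^\ell(x)\,dx,
$$
where $A_x$ is the interval containing $x$. Replace $A_x$ by $[x-R\eps,x+R\eps]$. Apart from $O(\eps)$ coming from the endpoints, for any $\ell'\ge\ell$ the error in $L^1$ is at most
$$
\E\bigl[\xi^\ell_n(I)\min\bigl(1,\xi_n(I)-\xi_n^{\ell'}(I)\bigr)\bigr]
+\E\int_I\xi_n^{\ell'}(x)\,\xi_n^{\ell'}\bigl(A_x\setminus[x-R\eps,x+R\eps]\bigr)\,dx .
$$
The first term is small for large $\ell'$. By (c), the second is then small for large $R$ and small mesh. So (b) gives $\sum_Ap^\ell(A)\uparrow c_\ell\nu^\ell(I)$, where $c_\ell=\lim_Rc_{\ell,R}$. Interchanging two increasing limits, we get
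$$
\sum_Ap(A)\uparrow\lim_\ell c_\ell\nu^\ell(I).
$$
By tightness and Step 2, $0<1-p(I)=\prod_A(1-p(A))$, so this limit is finite.

In the critical case $c_\ell=a$, so $\nu$ is finite and hence non-atomic. In the extremal case it follows that $c_\ell$ has a finite limit $c=c(g)$. In both cases the same argument applied to $A$ gives $p(A)\le c\nu(A)$. Thus $\max_Ap(A)\to0$, and $1-p(I)=e^{-c\nu(I)}$. The result does not depend on the subsequence, which proves \eqref{laplace}.

We have $c(g)>0$, because $\xi_n^\ell(I)$ is bounded in $L^2$ and its mean has a positive limit. Also $c(g(\cdot-w))=e^wc(g)$. In the critical case, \eqref{laplace} with $a=1$ and $a=2$ gives strong convergence in $L^2$. Hence
\begin{equation}\label{critV}
\sqrt n\int_Ie^{n-V(z)}\,dx\to\nu(I)\quad\text{in probability}.
\end{equation}

\medskip\noindent{\em Step 4. Positivity.}
By (b), $\P(\nu([1,2])>0)>0$. Rescaling $W$ amounts to rescaling $z$ and the stopping height, and by \eqref{dY} a change of that height changes $D$ by a bounded amount. Brownian scaling is ergodic, so almost surely $\nu([2^{-j},2^{1-j}])>0$ for infinitely many $j>0$.

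Now stop the flow when the left endpoint of $I$ reaches a small $\delta>0$. The image of $I$ contains $[\delta,|I|]$. Formula \eqref{right} holds at this time too, so by \eqref{critV}
$$
\P(\nu(I)>0)\ge\P\bigl(\nu([\delta,|I|])>0\bigr)\to1\qquad(\delta\to0).
$$

\medskip\noindent{\em Step 5. Conclusion.}
On $\mathcal B_y$ the values of $g$ below $-y$ play no role. By Proposition \ref{upper}, the points with $V-v_n>w$ contribute to $e^n\int_Ie^{-p(V-v_n)}dx$ an amount whose mean on $\mathcal B_y$ is at most $C\sum_{k\ge w-1}(y+k)^3e^{(1-p)k}$. By monotone approximation, \eqref{laplace} therefore extends to
$$
g(v)=ae^{-pv}\qquad\text{and}\qquad g(v)=a\min(1,(w-v)_+).
$$
The constants remain finite by tightness.

For the first function, the shift rule gives $c(g)=c_pa^{1/p}$. For the second, $\xi_n(I)=0$ if $\min_IV\ge v_n+w$, while the Lipschitz property gives $\xi_n(I)\ge ca\delta^2$ if $\min_IV<v_n+w-\delta$. As $a\to\infty$, the constant $c(g)$ increases to a limit of the form $c_*e^w$, which is finite by Lemma \ref{barrier}. We obtain
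$$
1\{\min\nolimits_IV\ge v_n+w\}\rightharpoonup\exp(-c_*e^w\nu(I)).
$$
By Step 2, all these limits remain valid when $V$ is replaced by $V-\phi(x)$ and $\nu$ by $e^\phi\nu$, for a step function $\phi$. Weak convergence is preserved under multiplication by indicators. So by uniform approximation $\phi$ may be any random continuous function.

By scaling we may assume that $T=1/8$. Then $s(z)>T$ for small $\eps$, and
$$
\eps^{b+1}|f'(z)|^t=e^{-V(z)+\phi_0(f(z))}.
$$
Here $-\phi_0(\zeta)/t$ is the logarithm of the modulus of the derivative of the flow started from $\zeta$ at time $T$ and stopped at height $1$. This is a continuous function on $\{0<\Im\zeta<1\}$. If $I$ lies in the bulk, then $\phi_0(f(x+i\eps))\to\phi_0(f(x))$ uniformly on $I$. Theorem \ref{main} follows with $\nu_f=e^{\phi_0\circ f}\nu$. \qed

\begin{proof}[Proof of Corollary \ref{holder}]
Repeat the proof of Lemma \ref{barrier}, for all $u\ge0$, with
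$$
B(u)=\tfrac12\log(3+u)-(1+\delta)\log\log(3+u)-y .
$$
The probability of reaching this barrier is at most $Cy^3\sum_m m^{-3/2}e^{B(m)}\le C_\delta y^3e^{-y}$. So almost surely it is not reached for some $y$. Pass from $V$ to $f'$ as in Step 5.
\end{proof}

It remains to prove Propositions \ref{upper} and \ref{good}.

\section{The flow of one point}\label{s:point}

\subsection{Change of measure}

Write $Z=h_s(z)$, define $J$ by $\sinh J=\Re Z/\Im Z$, and use the {\em clock} $\sigma=\log(Y_s/\eps)=\int2|Z|^{-2}ds$. Then $|Z|=\eps e^\sigma\cosh J$, and It\^o's formula gives
$$
dJ=-(2+\tfrac\kappa4)\tanh J\,d\sigma+\sqrt{\kappa/2}\,dB_\sigma,\qquad D(z)=2\int_0^n\sech^2J\,d\sigma,
$$
with a standard Brownian motion $B$. In particular $s(z)<\infty$. The starting point is $N:=J_0=n+O(1)$. Put
$$
r=\frac{-1\pm\sqrt{1+2\mu}}{1+\kappa/4},\qquad q=2+\frac\kappa4-\frac{\kappa r}2,
$$
with the same sign as in $t_\pm$. Direct computation gives
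$$
t=r\Bigl(1+\frac\kappa4\Bigr)-\frac{\kappa r^2}8,\qquad b=\frac{\kappa r^2}8,\qquad\alpha=\frac{8(q-1)}{4q+\kappa},\qquad q>1 .
$$
The last inequality is the only place where we exclude $\kappa=4$ for $t=t_+$.

The process $|h_s'|^tY_s^{-b}|Z|^r$ is a constant times the stochastic exponential of $r\sqrt{\kappa/2}\int\tanh J\,dB$. Weighting by it up to time $s(z)$ gives a probability measure $\P^*$ under which
\begin{equation}\label{tilt}
dJ=-q\tanh J\,d\sigma+\sqrt{\kappa/2}\,dB_\sigma,\qquad\text{and}\qquad\Q=|z|^r\cosh^{-r}(J_n)\,\P^* .
\end{equation}
This diffusion is geometrically ergodic and reversible, with invariant law $\pi\propto\cosh^{-4q/\kappa}$. Note that $4q/\kappa+r>0$.

If $r<0$, its generator satisfies $\mathcal L\cosh^{2|r|}\le-2|r|\cosh^{2|r|}+C$, and so $\E^*\cosh^{2|r|}J_n\le C$. Hence for both signs $\Q(E)\le C\,\P^*(E)^{1/2}$ for every event $E$. We call a quantity {\em negligible} if it is $O(e^{-n^c})$.

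\subsection{Comparison with the points above}

The path of $J$ consists of a {\em descent} from $N$ to $0$, followed by an {\em ascent}, during which the height grows to $1$. For $0\le u\le N$ let $\sigma(u)$ be the clock and $\rho(u)$ the time at which $J$ first hits $N-u$. The value of $|Z|$ at that moment is
$$
L_u\asymp e^{\sigma(u)-u}.
$$
The {\em block} at depth $u$ is the time interval from $\rho(u)$ until the height reaches $\min(L_u,1)$. The {\em size} of a time interval is $\sup|Z|+\int|Z|\,d\sigma$ over it.

By \eqref{flow}, the size bounds, up to a constant, both the oscillation of $W$ and the square root of the duration. So during the interval no point of the half-plane moves by more than $C$ times the size. Real points farther than that from $0$ survive and obey the same bound.

\begin{lemma}\label{compare}
Let $K\ge1$. Suppose that the descent ends below height $1$, that $L_u\le e^KL_{u'}$ for all $u'\le u$, and that the block at depth $u$ has size at most $e^KL_u$. Then:
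\begin{enumerate}
\item[(a)] every $\zeta\in\C$ with $|\zeta-z|\le e^{-u}/(CK)$ survives until time $\rho(u)$, and its clock then shows $\sigma(u)+O(1)$;
\item[(b)] $D(z)-D(z_u)$ equals the increment of $d_s(z)$ over the block, up to $O(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The hypothesis gives $\sigma(u)-\sigma(u-i)\le i+K+C$. Hence
$$
\int_0^{\sigma(u)}e^{N-u-J}d\sigma\le CK .
$$
Let $\Delta=h_s(\zeta)-Z$ and $\omega=|\Delta/Z|$. As long as $\omega\le1/2$ we have $\partial_\sigma\log|\Delta|\le1+2\omega$. If also $\int\omega\,d\sigma\le1$, then $|\Delta|\le e^{2+\sigma}|\zeta-z|$, and therefore $\omega\le C|\zeta-z|e^u\,e^{N-u-J}$. For a large constant in (a), this improves both assumptions. So they hold until $\rho(u)$. The two clocks differ by $O(\int\omega\,d\sigma)$, which proves (a).

For (b) take $\zeta=z+ie^{-u}/(CK)$, which is within hyperbolic distance $O(K)$ of $z_u$. At time $\rho(u)$ the values of $d$ at $z$ and $\zeta$ are at most $C\int(\omega^2+\sech^2J)\,d\sigma\le CK$. The image of $\zeta$ has height at least $cL_u/K$ and modulus at most $2L_u$.

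At the end of the block the images of both points have height at least $e^{-CK}L_u$ and modulus at most $e^{CK}L_u$. By \eqref{dY}, $d(\zeta)$ grows by $O(K)$ during the block. By the Lipschitz property, the remaining terms in \eqref{markov} for $z$ and $\zeta$ differ by $O(K)$.
\end{proof}

\subsection{Two random walks}

Under $\P^*$ the parts of the descent across disjoint ranges of levels of $J$ are independent, and their laws do not depend on $n$. By Girsanov's theorem, the part above level $w$ is within total variation $Ce^{-2w}$ of Brownian motion with drift $-q$. The process $\Theta_k=J_{\sigma(N)+k}$ is independent of the descent. The ascent lasts $k_*=n-\sigma(N)$, which is typically close to $k_0=(1-1/q)n$.

The modulus $|Z|$ passes through each scale once in the descent and once in the ascent. We pair these passages, reading from either end.
\begin{itemize}
\item In the {\em outer reading}, $U_k=\inf\{u:u-\sigma(u)=k\}$ and $\Theta^\out_k=J_{n-k}$. The $k$-th {\em shell} consists of the descent through the depths $[U_{k-1},U_k]$ and of $\Theta^\out$ on $[k-1,k]$.
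\item In the {\em inner reading}, $U_k=\inf\{w:w-\sigma(N)+\sigma(N-w)=k\}$ and $\Theta^\inn=\Theta$. The $k$-th shell consists of the descent through the depths $[N-U_k,N-U_{k-1}]$ and of $\Theta$ on $[k-1,k]$.
\end{itemize}
In either reading, let $\eta_k$ be $1$ plus the oscillation of $J$ on the descending part of the $k$-th shell plus the maximum of $|\Theta|$ on its ascending part. Put $D_k=2\int_0^k\sech^2\Theta$ and
$$
S_k=\pm t\Bigl(D_k-\alpha U_k-\frac8{4q+\kappa}\log\frac{\cosh\Theta_k}{\cosh\Theta_0}\Bigr),
$$
with $+$ for the outer and $-$ for the inner reading.

Let $\bP^\inn$ be the law of the inner reading with $N=\infty$. Let $\bP^\out$ be the law under which the descent has constant drift $-q$, and $\Theta^\out$ is an independent diffusion \eqref{tilt} with initial law proportional to $\cosh^{-r}\pi$.

With constant drift, $U_k-k$ is the time at which a Brownian motion with drift $q-1$ first reaches $k$. So $U$ has independent increments with mean $q/(q-1)$. Moreover,
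$$
\frac{8}{4q+\kappa}\,\mathcal L\log\cosh=2\sech^2-\bar c,\qquad\bar c=\frac{8q}{4q+\kappa}=\frac{\alpha q}{q-1}.
$$
Thus under $\bP^\out$ the process $S$ is the sum of a centered random walk and an independent stochastic integral with bounded integrand. Under $\bP^\inn$ the same is true up to the error in the drift, which is exponentially small because $U_k\ge k$. Consequently, under both laws:
\begin{itemize}
\item the $\eta_k$ have uniformly exponential tails;
\item given the past, $\Delta S_k=S_k-S_{k-1}$ has uniformly exponential tails and mean $O(e^{-ck})$;
\item given the first $k$ shells, $S_{k+m}$ falls in any interval of length $\delta\sqrt m$ with probability at most $C\delta$, once $m$ is large in terms of $\delta$;
\item given the first $k$ shells, $(S_{k+m\cdot}-S_k)/\sqrt m$ converges to a Brownian motion, uniformly over $|\Theta_k|\le m^{1/4}$.
\end{itemize}

Fix $\theta=1/20$, and define
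\begin{align*}
\Lambda_m&=\max\bigl(1,\max\nolimits_{k\le m}\eta_k/k^\theta\bigr),\\
A_{y,\lambda}(m)&=\{S_k\ge-y-\lambda k^{1/4}\text{ for }k\le m\},\\
\mathcal G_\ell(m)&=\{\Lambda_m\le\ell,\ \ S_k\ge k^{1/4}-\ell\text{ for }k\le m\}.
\end{align*}

\begin{lemma}\label{walk}
Let $\bP$ be $\bP^\inn$ or $\bP^\out$, and let $y,\lambda,\ell\ge1$.
\begin{enumerate}
\item[(a)] $\bP(A_{y,\lambda}(m),\ \Lambda_m\ge\ell)\le C(y+\lambda^2)e^{-c\ell}m^{-1/2}$.
\item[(b)] Let $E$ be the event that $S_m<m^{0.49}$ or $S_k<k^{1/4}-\ell$ for some $k\le m$. Then $\lim_\ell\limsup_m\sqrt m\,\bP(A_{y,\lambda}(m)\cap E)=0$.
\item[(c)] If $\Psi$ is a bounded function of the first $j$ shells and $\varphi$ is bounded and Lipschitz, then
$$
\sqrt m\,\bE[\Psi\,\varphi(S_m/\sqrt m);\mathcal G_\ell(m)]\to H_\ell(\Psi)\int\varphi\,d\varrho .
$$
Here $\varrho(dw)=c\,we^{-c'w^2}dw$ on $(0,\infty)$, $|H_\ell(\Psi)|\le C\bE[|\Psi|(\ell+|S_j|)]$, and $H_\ell(1)>0$ for large $\ell$.
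\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $X_k=S_k+y+\lambda k^{1/4}$, let $\tau$ be the first $k$ with $X_k<0$, and put $P(m)=\bP(\tau>m)$. The undershoot is bounded by
$$
|\Delta S_\tau|\le\tau^{1/4}+\sum_k|\Delta S_k|\,1\{|\Delta S_k|>k^{1/4}\},
$$
and the sum has bounded mean. Optional stopping gives
$$
\bE[X_m;\tau>m]\le Cy+C\lambda\,\bE(\tau\wedge m)^{1/4}.
$$
Distinguishing whether $X_{2m}\le\delta\sqrt m$, for a small $\delta$, we get
$$
P(2m)\le\tfrac14P(m)+Cm^{-1/2}\,\bE[X_{2m};\tau>2m]
$$
for large $m$. So $a_j=2^{j/2}P(2^j)$ satisfies
$$
a_{j+1}\le\tfrac12a_j+C(y+\lambda)+C\lambda\sum_{i\le j}2^{i/4}P(2^i).
$$
Take $C'$ large. The terms with $2^{i/4}\le C'\lambda$ contribute $O(\lambda^2)$, and the others at most $\frac14\max_{i\le j}a_i$. Hence $P(m)\le C(y+\lambda^2)m^{-1/2}$.

The same bound holds for the walk restarted at any stopping time. If $\Lambda_m\ge\ell>1$, then $\eta_i\ge\ell i^\theta$ for some $i\le m$. Restart at $i$ when $i\le m/2$, use the tail bound alone when $i>m/2$, and sum over $i$.

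(b) Suppose the first $k$ with $S_k<k^{1/4}-\ell$ lies in $[2^j,2^{j+1})$, and $k\le m/4$. Restarting there, we bound the probability by $C_{y,\lambda}2^{-j/2}2^{j/4}m^{-1/2}$. The least possible $j$ tends to infinity with $\ell$. In the remaining cases $\min_{[m/4,m]}S$ lies in a fixed interval of length $o(\sqrt m)$. By the invariance principle, this has conditional probability $o(1)$ given the first $m/8$ shells. Apply (a) to these shells.

(c) Now let $X_k=S_k+\ell-k^{1/4}$, and let $\tau$ be the first $k$ for which $\mathcal G_\ell(k)$ fails. By (a), $\bP(\tau>k)\le C\ell/\sqrt k$, so $\bE\tau^{1/4}\le C\sqrt\ell$. The increments of $\bE[\Psi X_m;\tau>m]$ are summable. Indeed, the drift and the undershoot are controlled by $\bE\tau^{1/4}$, and $\sum_k\bE[|X_k|;\eta_k>\ell k^\theta]\le C$. Call the limit $H_\ell(\Psi)$. Optional stopping gives $H_\ell(1)\ge\ell-C\sqrt\ell$.

Condition on the first $\delta m$ shells. Outside an event of probability $o(m^{-1/2})$, the invariance principle shows that the rest of the walk contributes $u_\delta(X_{\delta m}/\sqrt m)+o(1)$. Here $u_\delta(w)$ is the mean of $\varphi$ at time $1-\delta$ for the limiting Brownian motion, started at $w$ and killed at $0$. The term $o(1)$ is multiplied by $\bP(\tau>\delta m)$ and can be discarded.

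By the reflection principle $|u_\delta(w)|\le Cw$, and $u_\delta(w)/w\to\int\varphi\,d\varrho$ as $w,\delta\to0$. Finally, $\bE[X_{\delta m}^2;\tau>\delta m]\le C_\ell\sqrt{\delta m}$ by optional stopping. So the values $X_{\delta m}>\delta^{1/4}\sqrt m$ contribute $O(\delta^{1/4})$. Let $\delta\to0$. The bound on $H_\ell(\Psi)$ follows by restarting at $j$.
\end{proof}

\subsection{Gluing the two readings}

Let $\bE$ now denote expectation under $\bP^\inn\otimes\bP^\out$, and put $c_0=\int\cosh^{-r}d\pi$.

\begin{lemma}\label{glue}
Let $\Psi_1$ and $\Psi_2$ be functions, bounded by $1$, of the first $m_1$ inner and the first $m_2$ outer shells. The following identities hold up to negligible errors.
\begin{enumerate}
\item[(a)] If $m_1+m_2\le k_0-n^{0.7}$, then $\Q[\Psi_1\Psi_2]=c_0x^r\,\bE[\Psi_1\Psi_2]$.
\item[(b)] Let $m_1,m_2\ge cn$ and $(k_0-m_1-m_2)/n\to\delta>0$. Let $\Psi_1=\Psi_1(v)$ also depend on a parameter $v$, in a Lipschitz way, and vanish outside an interval of bounded length in $[-4\sqrt n,4\sqrt n]$. Then
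$$
\Q[\Psi_1(V(z))\Psi_2]=\frac{c_0x^r}{\sqrt n}\int\bE\Bigl[\Psi_1(v)\Psi_2\Bigl\{\gamma_\delta\Bigl(\frac{S^\out_{m_2}-S^\inn_{m_1}-v}{\sqrt n}\Bigr)+o(1)\Bigr\}\Bigr]dv .
$$
Here $o(1)$ is uniform, and $\gamma_\delta$ is a centered Gaussian density with variance proportional to $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Outside a negligible event, $k_*$ and the $U_k$ are within $n^{0.6}$ of $k_0$ and $kq/(q-1)$. The two readings then use disjoint parts of the descent, and the outer one stays above level $cn^{0.7}$. Given the descent and $\Theta$ on $[0,m_1]$, the diffusion $\Theta$ has time $n^{0.7}/2$ to mix before $k_*-m_2$. Reversibility gives (a). Here and below, the unbounded weights are handled on negligible events by H\"older's inequality.

For (b), condition on $\Theta$ and on the two parts of the descent that are read. The rest of the descent crosses $M=N-U^\inn_{m_1}-U^\out_{m_2}\asymp n$ levels. Its contribution to $D(z)$ is negligible, and we may replace its drift by $-q$. Its duration then has an explicit inverse Gaussian density. So $k_*$ has a conditional density $P(k)$. Up to a uniform error $o(n^{-1/2})$, this is a Gaussian density with variance $\kappa M/2q^3$ and mean
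$$
m_1+m_2+(1-1/q)M+O(1).
$$

In the integral against $P(k)\,dk$, change the variable to $d=2\int_0^k\sech^2\Theta$. Let $\vartheta_d$ be $\Theta$ in this time, so that $dk=\frac12\cosh^2\vartheta_d\,dd$. Then $d=\alpha n+v/t-D^\downarrow$, where $v=V(z)$. The contribution $D^\downarrow$ of the descent is at most $n^{0.1}$ outside a negligible event.

The process $\tanh\vartheta$ is a Jacobi diffusion, reversible with respect to the image of $\pi'=2\bar c^{-1}\sech^2\pi$. By the expansion in Jacobi polynomials, the transition density of $\vartheta$ relative to $\pi'$ is $1+O(e^{-cd})$ for $d\ge1$, uniformly in both endpoints.

For fixed $d$, consider three pieces of $\vartheta$: the first $\bar cm_1+n^{0.7}$ units of time, the last $\bar cm_2+n^{0.7}$ units, and a core separated from them by gaps of length $n^{0.3}$. Up to a negligible error in density these pieces are independent, and the last two named are stationary. The weight $\frac12\cosh^{2-r}\vartheta_d$ turns $\pi'$ into $\bar c^{-1}\cosh^{-r}\pi$.

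Outside a negligible event, the first and the last piece contain the two readings. Moreover, on every stretch of $d$-length $O(n^{0.7})$, the $k$-length equals $1/\bar c$ times the $d$-length up to $n^{0.4}$. This follows from the martingale formula for $D_k$ above. Since $1-1/q=\alpha/\bar c$, the argument of $P$ differs from its mean by
$$
\frac{v+S^\inn_{m_1}-S^\out_{m_2}}{\bar c\,t}+\Xi+o(\sqrt n),
$$
where $\Xi$ is the centered $k$-length of the core. By the central limit theorem $\Xi/\sqrt n$ is asymptotically Gaussian. Averaging over it proves (b).
\end{proof}

Let $\mathcal T$ be the event that $|k_*-k_0|\le n^{0.6}$ and that, in both readings and for all $k\le k_0-n^{0.7}$,
$$
\eta_k\le n^{\theta/2},\qquad|U_k-kq/(q-1)|\le n^{0.6},\qquad|S_k|\le n^{0.01}\sqrt k .
$$
Its complement has negligible $\Q$-measure. On $\mathcal T$ the values $\Lambda^\inn_m$ and $\Lambda_m^\out$ do not depend on $m\ge\sqrt n$. We denote their maximum by $\Lambda$, and put
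$$
\la u=1+\min(u,N-u),\qquad K(u)=C\Lambda^2\la u^\theta .
$$

\begin{lemma}\label{regular}
On $\mathcal T$, the block at any depth $u$ has size at most $e^{K(u)}L_u$, and
\begin{equation}\label{progress}
\log(L_u/L_{u'})\ge\sqrt{u'-u}-\min(K(u),K(u')),\qquad u\le u'.
\end{equation}
If the depth $u$ belongs to the $k$-th outer, respectively inner, shell, where $k\le k_0-n^{0.7}$, then
\begin{equation}\label{ray}
V(z_u)=S_k^\out+O(\Lambda^3k^{1/10}),\quad\text{resp.}\quad V(z_u)-V(z)=S^\inn_k+O(\Lambda^3k^{1/10}).
\end{equation}
In these two cases $u$, respectively $N-u$, lies in $[k-1,\Lambda k^{1+\theta}]$.
\end{lemma}

\begin{proof}
The $k$-th shell spans between $1$ and $\eta_k\le\Lambda k^\theta$ units of depth, which gives the last claim. It lasts at most $\eta_k$ units of clock. On it $\log|Z|$ equals $-k+O(\eta_k)$ in the outer reading and $k-k_*+O(\eta_k)$ in the inner one.

A block starting in a given shell meets only finer shells and $O(\eta_k)$ coarser ones. Summing their sizes gives the first claim. We use the outer reading for $u\le N/2$, where the shells beyond its range are smaller by a factor $e^{-cn}$, and the inner reading otherwise.

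For \eqref{progress}, suppose that both depths are at most $0.55N$, or both are at least $0.45N$. Put $\Delta=u'-u$ and $m=\min(\la u,\la{u'})$. The shells between the two depths have $\eta_k\le\eta:=C\Lambda(m+\Delta)^\theta$. Hence the left side is at least $\Delta/\eta-C\eta$. This exceeds $\sqrt\Delta$ if $\Delta\ge C'\eta^2$. Otherwise $\sqrt\Delta\le C\eta$, which forces $\eta\le C\Lambda^2m^\theta$. So \eqref{progress} holds in both cases. For the remaining pairs of depths its left side is at least $cn$.

We can now apply Lemma \ref{compare}(b) at the depths $U_k^\out$ and $N-U^\inn_k$. There $L_u\asymp e^{-k}$ and $L_u\asymp e^{k-k_*}$ respectively. The descent contributes $O(\Lambda^2)$ to $D(z)$. Together with the Lipschitz property, this gives \eqref{ray}.
\end{proof}

\section{Proofs of the moment estimates}\label{s:est}

\subsection{Upper bounds and the choice of good points}

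\begin{proof}[Proof of Proposition \ref{upper}]
The bound on the total mass follows from \eqref{tilt}. For the other two bounds we may assume that $y\le\sqrt n$, and hence that $|v|\le3\sqrt n$.

Split $\mathcal T$ according to the integer $\lambda=\lceil\Lambda\rceil$. By Lemma \ref{regular}, $R_y$ implies $A_{y,C\lambda^3}$ for the outer walk, and $R_y'$ implies it for the inner walk. In one of the two readings $\Lambda_m\ge\max(1,\lambda-1)$. Apply Lemma \ref{glue} with $m_1=m_2=\lfloor k_0/3\rfloor$, and then Lemma \ref{walk}(a). The two measures are bounded by
$$
C\sum_\lambda(y+\lambda^6)e^{-c\lambda}n^{-1/2}\qquad\text{and}\qquad C\sum_\lambda(y+\lambda^6)^2e^{-c\lambda}n^{-3/2}.\qedhere
$$
\end{proof}

We now define the events of Proposition \ref{good}. Put $m_+=\lfloor k_0/2+n^{0.8}\rfloor$ and $m'=\lfloor k_0-n^{0.8}\rfloor$, and let
\begin{align*}
G_\ell&=\mathcal T\cap\mathcal G^\inn_\ell(m_+)\cap\mathcal G_\ell^\out(m_+)&&\text{(extremal case)},\\
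G_\ell&=\mathcal T\cap\{\Lambda^\inn_{\sqrt n}\le\ell\}\cap\mathcal G_\ell^\out(m')\cap\{S^\out_{m'}\ge n^{0.45}\}&&\text{(critical case)}.
\end{align*}
From now on constants may depend on $\ell$ and $g$. When $\xi_n^\ell(x)\ne0$, Lemma \ref{regular} gives, for all $u$,
\begin{equation}\label{repel}
\begin{aligned}
V(z_u)&\ge\la u^{1/5}+v_n1_{u\ge N/2}-C&&\text{(extremal case)},\\
V(z_u)&\ge(1+u)^{1/5}-C&&\text{(critical case)}.
\end{aligned}
\end{equation}
In the critical case the depths beyond $U_{m'}^\out$ lie in the first $2n^{0.8}$ inner shells. On $\mathcal T$, the function $V$ varies there by only $O(n^{0.42})$.

Proposition \ref{upper} and \eqref{repel} give $\E\xi_n^\ell(x)\le C$. The Lipschitz property and \eqref{repel} give the last sentence of Proposition \ref{good}(c).

\begin{proof}[Proof of Proposition \ref{good}(a)]
On $\mathcal B_y$ the event $R_y$ holds. In the extremal case $R'_{y+C}$ also holds whenever $\xi_n(x)\neq0$. Repeat the previous proof with the complement of $G_\ell$ added. The terms with $\lambda>\lambda_0$ are small for large $\lambda_0$. If $\lambda\le\lambda_0\le\ell$, then $G_\ell$ can fail only through the event of Lemma \ref{walk}(b) for one of the walks.

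In the extremal case, apply Lemma \ref{glue}(b) with $m_+$ shells of that walk and $k_0/4$ shells of the other. In the critical case, apply Lemma \ref{glue}(a) with $m_1=\sqrt n$ and $m_2=m'$.
\end{proof}

\subsection{The first moment}

\begin{proof}[Proof of Proposition \ref{good}(b)]
We first reduce the test functions to finitely many shells. On $G_\ell$, the part of the trajectory inside the first $j$ outer shells has size at most $Ce^{-j/2}$. Removing it from $W$ changes $F$ by $O(e^{-j/2})$.

By \eqref{flow}, the rest of $W$ is determined by $x$, by these $j$ shells and by the independent increments after $s(z)$, up to an error that vanishes as $n\to\infty$. So we may replace $F$ by a bounded function $F_{x,j}$ of the first $j$ outer shells which does not depend on $n$. The error is $O(e^{-j/2})+o(1)$.

In the critical case, Lemmas \ref{glue}(a) and \ref{walk}(c) now show that
$$
\sqrt n\,\Q[F;G_\ell]\to\mathfrak h_\ell(x,F):=c\,x^r\,\bP^\inn(\Lambda_\infty\le\ell)\lim_jH^\out_\ell(F_{x,j}).
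$$
The limit in $j$ exists because the errors tend to $0$. The factor $\psi$ tends to $1$ uniformly.

In the extremal case the expectation in (b) equals $n^{3/2}\Q[F\Psi;G_\ell]$, where, with $v=V(z)-v_n$,
$$
\Psi=e^vg(v)\,\psi\Bigl(\int_{-R}^Rg\bigl(v+V(z+\eps w)-V(z)\bigr)\,dw\Bigr).
$$
We claim that the differences $V(z+\eps w)-V(z)$ are essentially determined by the first $j$ inner shells.

At the depth $u=N-U^\inn_j$, Lemma \ref{compare}(a) shows that $h_{\rho(u)}$ is conformal on a disc about $x$ whose radius is much larger than $R\eps$, when $j$ is large. By the Koebe theorem it maps $z+\eps w$ to within a small hyperbolic distance of $Z+w\Im Z$, and $d$ is small there. The motion of the latter points through the $j$ shells is determined by these shells, by scaling.

The map $h_s$ contracts the hyperbolic metric by the factor $e^{-d_s}$. So at the end of these shells the points are within distance $C_Re^{-D^\inn_j}$ of each other. This also bounds the difference of the remaining terms in \eqref{markov}. Finally, the event $\{D_j^\inn<\bar cj/2\}$ has exponentially small probability, and hence small $H_\ell^\inn$-measure. We may thus replace $\Psi$ by a function $\Psi_j(v)$ of $v$ and the first $j$ inner shells.

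Next we open a gap between the readings. Put $m_-=\lfloor k_0/2-\delta n\rfloor$, and replace $G_\ell$ by $\mathcal G^\inn_\ell(m_-)\cap\mathcal G^\out_\ell(m_+)$. Up to a negligible event, the difference is contained in
$$
\bigl(\mathcal G^\inn_\ell(m_-)\setminus\mathcal G^\inn_\ell(m_+)\bigr)\cap\mathcal G^\out_\ell(k_0/4).
$$
By Lemmas \ref{glue}(b) and \ref{walk}(c), its contribution is $O(\delta)$. By the same lemmas, the modified expectation converges to
$$
\Gamma(\delta)\,x^rH_\ell^\out(F_{x,j})\int H^\inn_\ell(\Psi_j(v))\,dv .
$$
Here $\Gamma(\delta)$ is, up to a normalizing factor, the integral of $\gamma_\delta$ of the difference of two independent variables whose laws are dilates of $\varrho$. Since $\varrho$ has a bounded continuous density, $\Gamma(\delta)$ has a positive finite limit as $\delta\to0$.

Let $\delta\to0$ and then $j\to\infty$. The limit is a constant $c_{\ell,R}$ times $\mathfrak h_\ell(x,F)$, and the constant is positive for $R=0$. A translation in $v$ gives the shift rule.
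\end{proof}

\subsection{The second moment}

\begin{proof}[Proof of Proposition \ref{good}(c) and (d)]
We take $K(u)=C\la u^\theta$, which is now deterministic. Put $K=K(j)$ and $j'=j+C_1K^2$, where $C_1$ is large. For large $j_0$ we have $j'-j\le\la j/2$.

Let $\rho=\rho(j')$, and let $\rho'$ be the first later time at which the height of $z$ equals $L_{j'}$. On $G_\ell$ the interval $[\rho,\rho']$ is the block at depth $j'$. By Lemma \ref{regular} its size is at most
\begin{equation}\label{small}
e^{(C-\sqrt{C_1})K}L_j .
\end{equation}

Cut this interval out of $W$ and join the remaining increments. The result $\tilde W$ is again a Brownian motion. Rescale the block by $1/L_{j'}$ and continue it by an auxiliary independent Brownian motion. This gives the flow of the deterministic point
$$
z'=\tanh(N-j')+i\sech(N-j'),
$$
whose depth is $n'=n-j'+O(1)$. By the strong Markov property and scaling, {\em this flow is independent of $\tilde W$}. We denote the corresponding functions by $\tilde V$ and $V'$.

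\medskip\noindent{\em The second point does not see the block.}
We claim that on $G_\ell(x)$ there is a map $\Phi$ on $[x+e^{-j},x+e^{1-j}]$ with $\frac12\le\Phi'\le2$ and $|\Phi(x_2)-x_2|\le e^{-j}/2$, such that
\begin{equation}\label{excise}
|V(x_2+iw)-\tilde V(\Phi(x_2)+iw)|\le C,\qquad0<w\le1 .
\end{equation}

By Lemma \ref{compare}(a) at depth $j'$, the real point $x$ survives until $\rho$. So $h_\rho$ is conformal on $\C\setminus(-\infty,x]$ and omits $0$ there. By the same lemma at depth $j$, the derivative of $h_{\rho(j)}$ at the real point $x+e^{-j}/(2CK)$ is comparable to $e^{\sigma(j)}\asymp e^jL_j$. Derivatives at surviving real points increase with time. The Koebe theorem in the slit plane therefore gives
$$
\varrho_2:=e^{-j}h_\rho'(x_2)\ge e^{-CK}L_j .
$$

The image of the disc $B(x_2,e^{-j})$ contains $B(h_\rho(x_2),\varrho_2/4)$. By \eqref{small}, if $C_1$ is large, the block moves the points of $B(h_\rho(x_2),\varrho_2/8)$ by an arbitrarily small multiple of $\varrho_2$. Hence $\Phi=h_\rho^{-1}\circ h_{\rho'}$ is conformal on $B(x_2,ce^{-j})$, real on the real line, and as close to the identity as required.

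In particular $x_2$ survives the block. At its end the height of $z$ is $L_{j'}\ge ce^{-j'}$. Choosing $j\ge j_0$ with $e^{1-j}\le\delta$ proves (d).

Let $\zeta=x_2+iw$ with $w\le c'e^{-j}$. After the block, $\zeta$ follows the same trajectory as $\Phi(\zeta)$ does under $\tilde W$. By the Koebe theorem $d_{\rho'}(\zeta)$ and $d_\rho(\Phi(\zeta))$ are bounded. So \eqref{markov} and the Lipschitz property give \eqref{excise}.

For larger $w$, both points in \eqref{excise} are within bounded hyperbolic distance of some $z_u$ with $u\le j$. By Lemma \ref{compare}(a) and \eqref{progress}, at time $\rho$ the height of $z_u$ is at least $cL_uK(u)^{-C}\ge e^{-CK}L_j$. By \eqref{small}, the block moves it by a bounded hyperbolic distance. Thus $V(z_u)=\tilde V(z_u)+O(1)$, and the claim is proved.

It follows from \eqref{repel} and \eqref{excise} that $\xi_n^\ell(x_2)\le C\tilde\xi(\Phi(x_2))$. Here $\tilde\xi$ is computed from $\tilde W$, and is defined as
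$$
e^n1\{R_C,\ R'_C,\ |\tilde V-v_n|\le C\}\qquad\text{or}\qquad\sqrt n\,e^{n-\tilde V}1_{R_C}
$$
in the extremal and the critical case respectively. By Proposition \ref{upper}, $\E\tilde\xi\le C$. Changing variables, we get on $G_\ell(x)$
\begin{equation}\label{second}
\xi_n^\ell([x+e^{-j},x+e^{1-j}])\le C\int_x^{x+4e^{-j}}\tilde\xi .
\end{equation}
The right side is a function of $\tilde W$ with mean at most $Ce^{-j}$.

\medskip\noindent{\em The first point is controlled by the block.}
The block of $z'$ at depth $u$ is the rescaled block of $z$ at depth $j'+u$, possibly cut short by $O(K(j'+u))$ units of clock. Apply Lemma \ref{compare}(b) to both flows. We find
$$
V'(z')-V'(z'_u)=V(z)-V(z_{j'+u})+O(K(j'+u)).
$$
Let $y=\lfloor V(z_{j'})\rfloor$. Taking $u=0$ gives $V'(z')=V(z)-y+O(K)$. By \eqref{repel}, the flow of $z'$ satisfies $R_{y+CK}$, and in the extremal case also $R'_{CK}$.

In the extremal case $y\ge c\la j^{1/5}+v_n1_{j'\ge N/2}$. For a given $y$, Proposition \ref{upper} bounds the probability that the block behaves in this way by
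$$
e^{v_n-y+CK-n'}\min\bigl(1,(y+K)^3n'^{-3/2}\bigr).
$$
Use the second term of the minimum if $j'<N/2$, and the first otherwise. Summing over $y$, we see that $\xi_n^\ell(x)$ is bounded by a function of the flow of $z'$ whose mean is at most
\begin{equation}\label{first}
e^{j}\exp\bigl(CK^2-c\la j^{1/5}\bigr).
\end{equation}

In the critical case $y\ge cj^{1/5}$, and
$$
\xi_n^\ell(x)\le C\sum_y\sqrt n\,e^{n-y+CK-V'(z')}1_{R_{y+CK}},
$$
where the sum is over these values of $y$. Since $n/n'\le Cj$, Proposition \ref{upper} again gives the bound \eqref{first} for the mean.

Finally, $K^2\le C\la j^{1/10}$. The two bounding variables are independent, so multiplying the means in \eqref{second} and \eqref{first} proves (c).
\end{proof}

\section{Remaining questions}\label{s:rem}

For $\kappa=4$ and $t=t_+$ we have $q=1$ and $\alpha_+=0$, and Theorem \ref{main} does not apply. The map is then not H\"older. Kavvadias, Miller and Schoug \cite{KMS} showed that its modulus of continuity is $(\log1/\delta)^{-1/3+o(1)}$, and a limit law in this case is not known to us.

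The constants $c_*$ and $c_p$ are defined by limits, and we do not compute them. We expect the theorem to hold in the bulk of radial and whole-plane SLE as well, and to have an analogue for complex exponents, which would describe the extremes of the winding. Neither statement is proved here.

\end{document}
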